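\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.0in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Claim}[theorem]{Claim}
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}

\title{The simultaneous Host Theorem in arbitrary bases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\mu$ be an ergodic $\times p$ invariant measure of positive entropy. Algom proved that if $m>p$ is an integer independent of $p$, then the orbit of a $\mu$ typical point under $(\times m,\times p)$ equidistributes for the product of Lebesgue measure and $\mu$. We prove this for any finite number of distinct bases independent of $p$, of any size. The bases may be arbitrary real numbers greater than $1$, and the initial point may be moved by maps that are merely differentiable, with non-zero derivative, almost everywhere. Already for one base, this removes the Pisot and $C^2$ assumptions from a theorem of Hochman and Shmerkin. For integer bases we also replace independence by a sharp condition on the derivatives, and show that positive entropy is necessary.
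\end{abstract}

\section{Introduction}
\subsection{Background and main results}
For a real number $\beta>1$, let $T_\beta(x)=\beta x \bmod 1$, acting on $[0,1)$. This map has a unique absolutely continuous invariant probability measure $\lambda_\beta$, the Parry measure \cite{Renyi, Parry}. When $\beta$ is an integer, $\lambda_\beta$ is the Lebesgue measure $\lambda$. A point that equidistributes for $\lambda_\beta$ under $T_\beta$ is called normal in base $\beta$. We write $\beta\sim\gamma$ if $\log\beta/\log\gamma$ is rational, and otherwise call $\beta$ and $\gamma$ independent.

Let $p,m\geq2$ be integers and let $\mu$ be $T_p$ invariant and ergodic, with positive entropy. Host \cite{Host} proved that $\mu$ almost every point is normal in base $m$ if $\gcd(m,p)=1$, a pointwise form of Rudolph's rigidity Theorem \cite{Rudolph}. The coprimality assumption was weakened by Lindenstrauss \cite{Lin}, and then reduced to $m\not\sim p$ by Hochman and Shmerkin \cite{HS}. A short Fourier analytic proof was later found by Hochman \cite{HoShort}. The result of \cite[Theorem 1.10]{HS} is in fact more general: if $\mu$ is $T_\gamma$ ergodic with positive entropy, $\beta\not\sim\gamma$ is a \emph{Pisot} number, and $f$ is a $C^2$ diffeomorphism, then $f(x)$ is almost surely normal in base $\beta$. Whether the Pisot assumption is needed was left open there; see also the remark following Problem 4.2 in \cite{AlgomSurvey}.

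Algom showed that two orbits of a typical point can be controlled together.
\begin{theorem*} (Algom, \cite{Algom})
Let $\mu$ be a $T_p$ invariant ergodic measure with positive entropy, and let $m>n>1$ be integers with $m\not\sim p$. For $\mu$ almost every $x$, the sequence $(T_m^kx,T_n^kx)$ equidistributes for $\lambda\times\mu$ if $n=p$, and for $\lambda\times\lambda$ if $n\not\sim p$.
\end{theorem*}
He also allowed certain affine changes of the initial point. The Theorem concerns two integer bases, and it does not describe the orbit under $T_m\times T_p$ when $m<p$. Our main result has none of these restrictions. Call a Borel map $f:[0,1)\to\mathbb{R}$ \emph{$\mu$-regular} if it is differentiable, with non-zero derivative, at $\mu$ almost every point. The values of $f$ are reduced modulo $1$ before $T_\beta$ is applied.

\begin{theorem} \label{main}
Let $\gamma>1$, and let $\mu$ be a $T_\gamma$ invariant ergodic measure with positive entropy. Let $\beta_1,\dots,\beta_d>1$ be distinct real numbers, each independent of $\gamma$, and let $f_1,\dots,f_d$ be $\mu$-regular. Then for $\mu$ almost every $x$,
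\begin{equation*}
\frac1N\sum_{k=0}^{N-1}\delta_{(T_\gamma^kx,\;T_{\beta_1}^kf_1(x),\;\dots,\;T_{\beta_d}^kf_d(x))}\longrightarrow\mu\times\lambda_{\beta_1}\times\dots\times\lambda_{\beta_d}
\end{equation*}
in the weak-* topology.
\end{theorem}

We make three remarks. First, the $\beta_i$ need not be independent of each other, and may lie on either side of $\gamma$. For instance, if $\mu$ is $T_5$ ergodic with positive entropy, then $(T_5^kx,T_2^kx,T_3^kx,T_4^kx,T_6^kx)$ almost surely equidistributes for $\mu\times\lambda^4$.

Second, the case $d=1$ answers the question of Hochman and Shmerkin. It also gives the Rudolph--Johnson Theorem \cite{Rudolph, Johnson} for all independent pairs of $\beta$-maps: \emph{if $\beta\not\sim\gamma$, $\mu$ is invariant under $T_\beta$ and $T_\gamma$, and almost all of its $T_\gamma$ ergodic components have positive entropy, then $\mu=\lambda_\beta=\lambda_\gamma$.} Indeed, $\mu$ almost every point is normal in base $\beta$, so $\mu=\lambda_\beta$ by $T_\beta$ invariance, and then $\mu=\lambda_\gamma$ by absolute continuity. This was known for Pisot $\beta$ \cite[Corollary 1.11]{HS}. See Fishbein \cite{Fishbein} for a result with one integer base and one base whose expansion of $1$ is suitably restricted.

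Third, for integer bases the entropy assumption is necessary as well as sufficient: for every zero entropy $\mu$, the conclusion fails for a generic $C^1$ diffeomorphism (Proposition \ref{zero}). We do not know whether non-atomicity suffices when all the $f_i$ are the identity. That would imply Furstenberg's $\times2,\times3$ Conjecture. See \cite{HoZero} for recent work on density of orbits in zero entropy.

Theorem \ref{main} is the special case of the next result in which $\mu$ is supported on the diagonal.

\begin{theorem} \label{multi}
Let $\gamma_1,\dots,\gamma_d>1$, and let $\mu$ be a probability measure on $[0,1)^d$ that is invariant and ergodic under $S=T_{\gamma_1}\times\dots\times T_{\gamma_d}$. Let $s\leq d$. For $1\leq i\leq s$, suppose that the marginal $P_i\mu$ has positive entropy, that $f_i$ is $P_i\mu$-regular, and that $\beta_i>1$. If the ratios $\log\beta_i/\log\gamma_i$ are irrational and distinct, then for $\mu$ almost every $x$ the sequence
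\begin{equation*}
\big(S^kx,\;T_{\beta_1}^kf_1(x_1),\dots,T_{\beta_s}^kf_s(x_s)\big)
\end{equation*}
equidistributes for $\mu\times\lambda_{\beta_1}\times\dots\times\lambda_{\beta_s}$.
\end{theorem}

The closest earlier result is in \cite{Algom2}. It treats $T_p\times T_p$ invariant measures, and their orbits under $T_m\times T_n$ for distinct integers $m,n\not\sim p$, or for $p\not\sim m>n=p$. It assumes that some non-principal linear projection of $\mu$ drops dimension, and this can fail \cite{Algom3}. Theorem \ref{multi} requires only positive entropy of the marginals. Meiri and Peres \cite{MP} studied pairs of diagonal integer maps with coprime corresponding entries. We need no coprimality, though we do not treat the case in which two of the ratios coincide.

Finally, for integer bases we can allow repeated bases and bases that depend on $p$.

\begin{theorem} \label{dependent}
Let $p,m_1,\dots,m_d\geq2$ be any integers, and let $\mu$ be a $T_p$ invariant ergodic measure with positive entropy. Let $f_1,\dots,f_d$ be $\mu$-regular. Suppose that for every $m$ and $\mu$ almost every $x$, the numbers $f_i'(x)$ with $m_i=m$, together with the number $1$ if $m\sim p$, are linearly independent over $\mathbb{Q}$. Then for $\mu$ almost every $x$ the sequence
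\begin{equation*}
\big(T_p^kx,\;T_{m_1}^kf_1(x),\dots,T_{m_d}^kf_d(x)\big)
\end{equation*}
equidistributes for $\mu\times\lambda^d$.
\end{theorem}

For linear maps $f_i(x)=t_ix$, the condition is necessary if the conclusion is to hold for every such $\mu$ (Section \ref{sec dep}). As an example, $x^2$, $e^x$ and $\sqrt2\,x$ are almost surely normal in every integer base, including $p$. For self-similar measures, related results on non-linear images and on irrational dilates appear in \cite[Theorem 1.7]{HS} and \cite{DGW}.

\subsection{On slices and the proof of Theorem \ref{main}}
Our main tool is a counting estimate. Given $\beta,\gamma>1$, put
\begin{equation*}
\theta=\frac{\log\beta}{\log\gamma},\qquad n_k=\lfloor k\theta\rfloor,\qquad u_k=k\theta-n_k,\qquad\text{so that }\beta^k=\gamma^{n_k+u_k}.
\end{equation*}
A $\gamma$-cylinder of generation $n$ is a non-empty set of points in $[0,1)$ whose first $n$ digits in base $\gamma$ are prescribed. About $e^{hn}$ such cylinders are typical for an ergodic measure of entropy $h$. The estimate says that, along an almost straight curve, exponentially fewer of them give a biased orbit under $T_\beta$.

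\begin{theorem} \label{slice}
Let $\beta\not\sim\gamma$, and let $\mu$ be a $T_\gamma$ invariant ergodic measure with entropy $h>0$. Let $t\neq0$, $\epsilon>0$, and let $F\in C([0,1])$ satisfy $\int F\,d\lambda_\beta=0$. For $N$ in an infinite set, let $E_N\subseteq[0,1)^2$ be non-empty, and let $w_{N,k}$ be complex numbers of modulus at most $1$. Suppose that:
\begin{enumerate}
\item For every $\gamma$-cylinder $D$ we have $\frac1{n_N}\#\{0\leq i<n_N:T_\gamma^ix\in D\}\to\mu(D)$, uniformly over $(x,y)\in E_N$.
\item There are $\epsilon_N\to0$ such that $|y-y'-t(x-x')|\leq\epsilon_N|x-x'|$ for all $(x,y),(x',y')\in E_N$.
\item For every $(x,y)\in E_N$ we have $\big|\frac1N\sum_{k<N}w_{N,k}F(T_\beta^ky)\big|\geq\epsilon$.
\end{enumerate}
If $\mathcal{N}_N$ is the number of $\gamma$-cylinders of generation $n_N$ that meet $P_1E_N$, then
\begin{equation*}
\limsup_{N\to\infty}\frac{\log\mathcal{N}_N}{n_N}<h.
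\end{equation*}
\end{theorem}

This is a relative of Furstenberg's slicing Conjecture, which was proved by Shmerkin \cite{Shmerkin} and Wu \cite{Wu}. Our proof borrows from that subject. Magnifying a large slice, so that its slope undergoes an irrational rotation, is Furstenberg's idea \cite{Fur}. The use of the zero entropy of this rotation comes from Wu \cite{Wu}, and applying a projection theorem to the resulting measures is the approach of Austin \cite{Austin}. Here we show that the slope has sublinear mutual information with the digits, which lets us use the classical energy argument for Marstrand's Theorem directly. The argument works conditionally on the weights. It involves no convolution of invariant measures, which is where the Pisot property enters in \cite{HS}.

The arbitrary weights are what give simultaneous equidistribution. The times $K\leq k\leq(1+\eta)K$ of an orbit under $T_\beta$ correspond to a window of $\gamma$-digits of $x$. Once the digits outside this window are fixed, the orbits in smaller bases are determined up to subexponentially many choices. So is the orbit under $T_\gamma$, whether $\gamma<\beta$ or $\gamma>\beta$. All of these orbits can then be treated as weights.

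\medskip
\noindent\textbf{Notation} We write $P_i$ for coordinate projections, $e(y)=\exp(2\pi iy)$, $r^+=\max(r,0)$, and $\|\cdot\|$ for the maximum norm on $\mathbb{R}^2$. Shannon entropy and mutual information are denoted by $H$ and $I$. For a stationary finite valued process $\xi$, we write $\xi_i^j=(\xi_i,\dots,\xi_j)$, $h(\xi)$ for the entropy, and $h(\xi|w)=h(\xi,w)-h(w)$.

\section{Preliminaries}
\subsection{Expansions in a real base}
The $k$-th $\beta$-digit of $y\in[0,1)$ is $b_k=\lfloor\beta T_\beta^{k-1}y\rfloor$. A cylinder of generation $k$ is an interval of positive length at most $\beta^{-k}$, on which
\begin{equation*}
T_\beta^ky=\beta^k\Big(y-\sum_{j\leq k}b_j\beta^{-j}\Big).
\end{equation*}
The $\beta$-shift is the closure of the set of all digit sequences. We use the following classical facts. The $\beta$-shift has topological entropy $\log\beta$ \cite{Renyi}. The digit process of $\lambda_\beta$ is its unique invariant measure of entropy $\log\beta$ \cite{Hofbauer}. This process has trivial tail $\sigma$-algebra \cite{Rokhlin}.

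\begin{Lemma} \label{cyl}
For every $C>0$, an interval of length $C\beta^{-k}$ meets at most $e^{o(k)}$ $\beta$-cylinders of generation $k$, uniformly in the position of the interval.
\end{Lemma}
\begin{proof}
Fix $r$, and let $\rho>0$ be smaller than the length of every cylinder of generation $r$. An interval of length at most $\rho$ meets at most two of these cylinders. Let $J$ be an interval with $|J|\leq\rho\beta^{-k}$, and let $D$ be a cylinder of generation $jr\leq k$. Then $T_\beta^{jr}(J\cap D)$ is an interval of length at most $\rho$, so $J\cap D$ meets at most two cylinders of generation $(j+1)r$. Hence $J$ meets at most $2^{1+k/r}$ cylinders of generation $k$. An interval of length $C\beta^{-k}$ is covered by $\lceil C/\rho\rceil$ such $J$, and $r$ is arbitrary.
\end{proof}

We also note that if $\mu$ is non-atomic and $f$ is $\mu$-regular, then $f\bmod1$ is $\mu$-regular, with the same derivative almost everywhere. Indeed, a point at which $f\in\mathbb{Z}$ and $f'\neq0$ is isolated in $f^{-1}(\mathbb{Z})$, so there are only countably many such points. Ergodic measures of positive entropy are non-atomic, so we may always assume that our maps take values in $[0,1)$.

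\subsection{Some facts from entropy theory}
The facts in this Section are standard, and we include their short proofs. Let $u$ be uniform in $[0,1)$, let $\xi$ be finite valued, and let $B_\xi\subseteq[0,1)$ be sets with $\lambda(B_\xi)\leq\rho<1$. Then
\begin{equation} \label{fano}
\mathbb{P}(u\in B_\xi)\cdot\log(1/\rho)\leq I(u;\xi)+\log2.
\end{equation}
To see this, recall that $I(u;\xi)$ is the relative entropy of the joint law with respect to the product law. It can only decrease on passing to the partition formed by the event $\{u\in B_\xi\}$ and its complement.

\begin{Lemma} \label{rotation}
Let $u$ be a random point of $\mathbb{R}/\mathbb{Z}$ and let $\xi$ be a finite valued process, such that $(u+k\theta,\xi_k)_{k\in\mathbb{Z}}$ is stationary. Then $H(\xi_1^\ell|u)\geq\ell h(\xi)$ for every $\ell$. Consequently, $I(u;\xi_1^\ell)=o(\ell)$.
\end{Lemma}
\begin{proof}
Let $\mathcal{Q}$ be the partition of the circle into $2^i$ equal arcs. The variables $\mathcal{Q}(u+j\ell\theta)$, $0\leq j<q$, jointly take at most $2^iq$ values. Therefore
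\begin{equation*}
H(\xi_1^{q\ell})\leq\log(2^iq)+qH(\xi_1^\ell|\mathcal{Q}(u)).
\end{equation*}
Divide by $q$, let $q\to\infty$, and then let $i\to\infty$. The last assertion follows since $H(\xi_1^\ell)=\ell h(\xi)+o(\ell)$.
\end{proof}

\begin{Lemma} \label{indep}
Let $(b_k,w_k)_{k\in\mathbb{Z}}$ be stationary and finite valued, with $b_1^\infty$ in the $\beta$-shift. If $h(b|w)=\log\beta$, then $b_1^\infty$ is distributed as the digit sequence of a $\lambda_\beta$ random point, and is independent of $w_0$.
\end{Lemma}
\begin{proof}
Since $h(b|w)\leq h(b)\leq\log\beta$, equality holds throughout. This identifies the law of $b$, and shows that $I(b_1^\ell;w_0^{\ell-1})=o(\ell)$. Fix $q\geq r$, and let $B=(b_{jq+1}^{jq+r})_{0\leq j<M}$. By the chain rule,
\begin{equation*}
H(B)\geq MH(b_1^r|b_{q+1}^\infty),\qquad H(B|w_0^{Mq-1})\leq MH(b_1^r|w_0).
\end{equation*}
The two left hand sides differ by $o(M)$, so $H(b_1^r|w_0)\geq H(b_1^r|b_{q+1}^\infty)$. The tail is trivial, so the last quantity tends to $H(b_1^r)$ as $q\to\infty$.
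\end{proof}

\begin{Lemma} \label{count}
Let $(\omega_n)_{n\geq1}$ be a finite valued ergodic process of entropy $\bar h$. Let $\phi$ be a map on its alphabet, and let $h$ be the entropy of $(\phi(\omega_n))_n$. Let $\mathcal{G}$ be a set of sequences containing no word of probability zero, on which the frequency of each word converges uniformly to its probability. Then, uniformly over intervals $J\subseteq[1,M]$ and words $\zeta$,
\begin{equation*}
\#\{\omega_J:\omega\in\mathcal{G},\ \phi(\omega_J)=\zeta\}\leq e^{(\bar h-h)|J|+o(M)},\qquad\#\{\omega_J:\omega\in\mathcal{G}\}\leq e^{\bar h|J|+o(M)}.
\end{equation*}
\end{Lemma}
\begin{proof}
The second bound is the first with $\phi$ constant. Fix $r$. For a word $z$ of length $r$ and positive probability, let $P(z)=\mathbb{P}(\omega_1^r=z\,|\,\phi(\omega_1^r)=\phi(z))$, and put $D_r=-\mathbb{E}\log P(\omega_1^r)$. Then $D_r/r\to\bar h-h$.

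For $\omega\in\mathcal{G}$, the sum of $-\log P$ over all subwords of $\omega_J$ of length $r$ is $D_r|J|+o(M)$. There are $r$ ways to cut $J$ into consecutive pieces of length $r$, leaving fewer than $r$ symbols at each end. For one of them, the product of $P$ over the pieces is at least $e^{-D_r|J|/r-o(M)}$. For a fixed cutting and a fixed $\zeta$, these products sum to at most $1$ over the possible contents of the pieces. So there are at most $e^{D_r|J|/r+o(M)}$ words, and $r$ is arbitrary.
\end{proof}

\section{Some properties of joint digit processes} \label{sec process}
Fix $\beta,\gamma>1$ and $t\neq0$. Implied constants in this Section may depend on them. For $(x,y)\in[0,1)^2$ and $k\geq1$, let $a_k$ be the word, possibly empty, formed by the $\gamma$-digits of $x$ in positions $(n_{k-1},n_k]$. Let $b_k$ be the $k$-th $\beta$-digit of $y$, and put $v_k=(a_k,b_k)$. These symbols belong to a finite alphabet.

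A \emph{block} of length $\ell$ is a string $V=v_{k+1}^{k+\ell}$ that arises from some $(x,y)$ and some $k\geq0$. Its \emph{position} $z(V)\in[0,1)^2$ is the point whose coordinates have the finite expansions $a_{k+1}\cdots a_{k+\ell}$ in base $\gamma$ and $b_{k+1}\cdots b_{k+\ell}$ in base $\beta$. Thus
\begin{equation} \label{position}
\|z(v_{k+1}^{k+\ell})-(T_\gamma^{n_k}x,T_\beta^ky)\|\leq\gamma\beta^{-\ell}.
\end{equation}
We have $n_{k+i}-n_k=\lfloor u_k+i\theta\rfloor$, and this has at most one jump as $u_k$ ranges over $[0,1)$. So the lengths $(|a_{k+1}|,\dots,|a_{k+\ell}|)$ have at most $\ell+1$ possible patterns. Together with \eqref{position} and Lemma \ref{cyl}, this gives, uniformly in $0\leq j\leq\ell$:
\begin{equation} \label{prefix}
\begin{gathered}
\text{the blocks of length }\ell\text{ with position in a given ball of radius }\beta^{-j}\\
\text{have at most }e^{o(\ell)}\text{ distinct prefixes of length }j.
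\end{gathered}
\end{equation}

Fix a finite set $\mathcal{W}$. Let $\Omega$ be the compact space of triples $(u,v,w)$, where $u\in\mathbb{R}/\mathbb{Z}$, $w\in\mathcal{W}^{\mathbb{Z}}$, and $v$ is a two sided sequence all of whose finite strings are blocks. It carries the map that adds $\theta$ to $u$ and shifts $v$ and $w$. Identify $u$ with a point of $[0,1)$, and let
\begin{equation*}
\pi_u(x,y)=y-t\gamma^ux.
\end{equation*}
For $\ell\geq1$, define the finite valued variables
\begin{equation*}
V=v_1^\ell,\qquad W=w_1^\ell,\qquad\bar u=\beta^{-\ell}\lfloor\beta^\ell u\rfloor,\qquad c=c(\bar u,V)=\lfloor\beta^\ell\pi_{\bar u}z(V)\rfloor.
\end{equation*}
For a probability measure $\nu$, put
\begin{equation*}
\Delta_\ell(\nu)=H_\nu(V\,|\,c,\bar u,W).
\end{equation*}
This is the entropy that remains inside a tube of width about $\beta^{-\ell}$ and slope $t\gamma^u$, given the weights.

\begin{Claim} \label{projection}
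If $\theta$ is irrational and $\nu$ is an ergodic invariant measure on $\Omega$, then
\begin{equation*}
\limsup_{\ell\to\infty}\frac{\Delta_\ell(\nu)}\ell\leq\big(h_\nu(v|w)-\log\beta\big)^+.
\end{equation*}
\end{Claim}
\begin{proof}
Write $\chi=h_\nu(v|w)$ and $\kappa=(\chi-\log\beta)^+$, and fix $\delta>0$. Let $\mathcal{T}(W)$ be the set of blocks $V'$ of length $\ell$ such that
\begin{equation*}
\nu\big((V')_{j+1}^\ell\,\big|\,W_{j+1}^\ell\big)\geq e^{-\chi(\ell-j)-\delta\ell}\qquad\text{for all }0\leq j<\ell.
\end{equation*}
Apply the Shannon--McMillan--Breiman Theorem to the time reversals of $(v,w)$ and of $w$. Almost surely, $-\log\nu(v_{1-i}^0|w_{1-i}^0)=i\chi+o(i)$, so the largest error for $i\leq\ell$ is $o(\ell)$. By stationarity, $\nu(V\in\mathcal{T}(W))\to1$.

At most $e^{\chi(\ell-j)+\delta\ell}$ members of $\mathcal{T}(W)$ have a given prefix of length $j$, since the conditional probabilities of their suffixes sum to at most $1$. By \eqref{prefix}, for large $\ell$, every $z\in\mathbb{R}^2$ and every $0\leq j\leq\ell$,
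\begin{equation} \label{balls}
\#\{V'\in\mathcal{T}(W):\|z(V')-z\|\leq\beta^{-j}\}\leq e^{\chi(\ell-j)+2\delta\ell}.
\end{equation}

Next, for $z=(x,y)\neq0$ and $\rho>0$,
\begin{equation} \label{transversal}
\lambda\{u\in[0,1):|\pi_uz|\leq\rho\}=O(\rho/\|z\|).
\end{equation}
Indeed, if $|y|>2|t|\gamma|x|$, then $|\pi_uz|\geq|y|/2$ for all $u$, and $|y|$ is comparable to $\|z\|$. Otherwise $|x|$ is comparable to $\|z\|$, and $u\mapsto\pi_uz$ is monotone with derivative at least $|tx|\log\gamma$ in absolute value.

There is a constant $C_0$ such that $c(\bar u,V')=c(\bar u,V)$ implies
\begin{equation*}
|\pi_u(z(V')-z(V))|\leq C_0\beta^{-\ell}.
\end{equation*}
Let $Q(u,V,W)$ be the number of $V'\in\mathcal{T}(W)$ that satisfy this inequality. Group the $V'$ according to the distance between $z(V')$ and $z(V)$. By \eqref{balls} and \eqref{transversal}, for large $\ell$ and all $V,W$,
\begin{equation*}
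\int_0^1Q(u,V,W)\,du=O\Big(\sum_{j=0}^\ell e^{\chi(\ell-j)+2\delta\ell}\beta^{-(\ell-j)}\Big)\leq e^{(\kappa+3\delta)\ell}.
\end{equation*}
So for every $(V,W)$, the set of $u$ with $Q(u,V,W)>e^{(\kappa+4\delta)\ell}$ has Lebesgue measure at most $e^{-\delta\ell}$. As $\theta$ is irrational, $u$ is uniformly distributed under $\nu$. By \eqref{fano} and Lemma \ref{rotation},
\begin{equation*}
\nu\big(Q(u,V,W)>e^{(\kappa+4\delta)\ell}\big)\leq\frac{I(u;V,W)+\log2}{\delta\ell}\longrightarrow0.
\end{equation*}

The set $\{V'\in\mathcal{T}(W):c(\bar u,V')=c\}$ is determined by $(c,\bar u,W)$. We have shown that, with probability $1-o(1)$, it contains $V$ and has at most $e^{(\kappa+4\delta)\ell}$ elements. Since $V$ has $e^{O(\ell)}$ possible values, $\Delta_\ell(\nu)\leq(\kappa+4\delta)\ell+o(\ell)$.
\end{proof}

The next Claim is the rigidity statement on which Theorem \ref{slice} rests.

\begin{Claim} \label{rigidity}
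Let $\theta$ be irrational, let $h>0$, and let $\nu=\int\nu_\tau\,d\tau$ be an invariant measure on $\Omega$ with its ergodic decomposition. Suppose that:
\begin{enumerate}
\item $h_{\nu_\tau}(a)\leq\theta h$ for almost every $\tau$.
\item $\Delta_\ell(\nu)\geq\theta h\ell-O(1)$ as $\ell\to\infty$.
\end{enumerate}
Then under $\nu$, the point $\sum_{j\geq1}b_j\beta^{-j}$ has law $\lambda_\beta$ and is independent of $w_0$.
\end{Claim}
\begin{proof}
Since $c$ is a function of $(\bar u,V)$,
\begin{equation*}
\Delta_\ell(\nu)=H_\nu(V,W|\bar u)-H_\nu(c,W|\bar u),
\end{equation*}
and the same holds for each $\nu_\tau$. By the ergodic decomposition of entropy and Lemma \ref{rotation},
\begin{equation*}
H_\nu(V,W|\bar u)\leq H_\nu(V,W)=\ell\int h_{\nu_\tau}(v,w)\,d\tau+o(\ell)\leq\int H_{\nu_\tau}(V,W|\bar u)\,d\tau+o(\ell).
\end{equation*}
By concavity of conditional entropy, $H_\nu(c,W|\bar u)\geq\int H_{\nu_\tau}(c,W|\bar u)\,d\tau$. Hence
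\begin{equation*}
\Delta_\ell(\nu)\leq\int\Delta_\ell(\nu_\tau)\,d\tau+o(\ell).
\end{equation*}
The quantities $\Delta_\ell(\nu_\tau)/\ell$ are uniformly bounded. Fatou's Lemma, Claim \ref{projection} and our two assumptions now give
\begin{equation*}
\theta h\leq\int\big(h_{\nu_\tau}(v|w)-\log\beta\big)^+d\tau\leq\int\big(\theta h+h_{\nu_\tau}(b|w)-\log\beta\big)^+d\tau.
\end{equation*}
The last integrand is at most $\theta h$. Since $\theta h>0$, it equals $\theta h$ only if $h_{\nu_\tau}(b|w)=\log\beta$. So this holds for almost every $\tau$, and Lemma \ref{indep} gives the conclusion for almost every $\nu_\tau$. The law of $b$ is the same in all these components, so the conclusion holds for $\nu$.
\end{proof}

\section{Proof of Theorem \ref{slice}} \label{sec slice}
Suppose the Theorem fails. Along a subsequence we then have $\mathcal{N}_N\geq e^{\theta hN-o(N)}$. Keep only one point of $E_N$ above each cylinder of generation $n_N$. After keeping at least a quarter of these points and multiplying the weights by a fourth root of unity, the average in assumption (3) has real part at least $\epsilon/2$ on $E_N$. Now round the weights to a finite set $\mathcal{W}$ that does not depend on $N$. We may thus assume that $\log|E_N|\geq\theta hN-o(N)$, that $v_1^N$ separates the points of $E_N$, and that
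\begin{equation} \label{bias}
\operatorname{Re}\frac1N\sum_{k<N}w_{N,k}F(T_\beta^ky)\geq\epsilon/4\qquad\text{for all }(x,y)\in E_N.
\end{equation}

Choose $(x,y)\in E_N$ and $k\in\{0,\dots,N-1\}$ uniformly and independently. Let $\nu_N$ be the law of
\begin{equation*}
\big(u_k,\ (v_{k+j})_{j\in\mathbb{Z}},\ (w_{N,k+j})_{j\in\mathbb{Z}}\big),
\end{equation*}
where undefined entries are filled with a fixed symbol. Passing to a subsequence, $\nu_N$ converges to an invariant measure $\nu$ on $\Omega$. By \eqref{bias},
\begin{equation} \label{limit bias}
\operatorname{Re}\int w_0\,F\Big(\sum_{j\geq1}b_j\beta^{-j}\Big)\,d\nu\geq\epsilon/4.
\end{equation}
We will check the two conditions of Claim \ref{rigidity}. The integral in \eqref{limit bias} is then zero, a contradiction.

\medskip
\noindent\textbf{Condition (1).} Let $\omega$ be the concatenation $a_1a_2\cdots$. The event that $\omega$ begins with a given word depends on finitely many coordinates. Each integer equals $n_k$ for at most $\lceil1/\theta\rceil$ values of $k$. So, by assumption (1), the law of $\omega$ under $\nu$ is at most $\theta\lceil1/\theta\rceil$ times the law of the $\gamma$-digits under $\mu$.

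By the Shannon--McMillan--Breiman Theorem for $\mu$, the cylinder of $\omega_1^n$ has $\mu$ measure $e^{-hn+o(n)}$ for $\nu$ almost every $\omega$. The same therefore holds almost surely for almost every $\nu_\tau$. The word $a_1\cdots a_\ell$ has length $\theta\ell+O(1)$, and there are at most $\ell+1$ patterns of lengths. Thus, for every $\delta>0$, the string $a_1^\ell$ lies with $\nu_\tau$ probability $1-o(1)$ in a set of $e^{(\theta h+\delta)\ell}$ strings. It follows that $h_{\nu_\tau}(a)\leq\theta h$.

\medskip
\noindent\textbf{Condition (2).} Fix $\ell$, and take $N$ so large that $\epsilon_N\leq\beta^{-\ell}$. In the random choice that defines $\nu_N$, let $Z=(k,v_1^k)$. Then $V=v_{k+1}^{k+\ell}$, and $Z$ determines $\bar u$ and $W$. If $(x,y),(x',y')\in E_N$ have the same $v_1^k$, then $|x-x'|\leq\gamma^{-n_k}\leq\gamma\beta^{-k}$, and by assumption (2),
\begin{equation*}
\big|\pi_{u_k}(T_\gamma^{n_k}x,T_\beta^ky)-\pi_{u_k}(T_\gamma^{n_k}x',T_\beta^ky')\big|=\beta^k|y-y'-t(x-x')|\leq\gamma\beta^{-\ell}.
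\end{equation*}
By \eqref{position}, given $Z$ the variable $c$ takes at most $C_1$ values, where $C_1$ does not depend on $\ell$ or $N$. Hence
\begin{equation*}
\Delta_\ell(\nu_N)\geq H(V|c,Z)\geq H(V|Z)-\log C_1.
\end{equation*}
Let $H_j$ be the entropy of $v_1^j$ for a uniform point of $E_N$. Then $H_j=O(j)$, and $H_j=\log|E_N|$ for $j\geq N$. So, as $N\to\infty$,
\begin{equation*}
H(V|Z)=\frac1N\sum_{k<N}(H_{k+\ell}-H_k)=\frac1N\sum_{j<\ell}(H_{N+j}-H_j)\geq\theta h\ell-o(1).
\end{equation*}
The law of $u$ under $\nu$ has no atoms, so the law of the finite valued variable $(\bar u,V,W)$ under $\nu_N$ converges to its law under $\nu$. Thus $\Delta_\ell(\nu)\geq\theta h\ell-\log C_1$, as required. \qed

\section{Proof of Theorems \ref{main} and \ref{multi}} \label{sec main}
Let $S$ and $\mu$ be as in Theorem \ref{multi}. Let $\omega_n(x)$ be the vector of the $n$-th digits of $x_1,\dots,x_d$ in the bases $\gamma_1,\dots,\gamma_d$. This is an ergodic process, whose entropy we denote by $\bar h$. We consider two kinds of sequences $(\phi_k)$ of Borel functions on $[0,1)^d$, all bounded by $1$ in modulus.
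\begin{itemize}
\item A sequence is an \emph{orbit sequence of speed $\alpha$} if $\phi_k(x)=F(T_\beta^kf(x_i))$, where $F\in C([0,1])$, $f:[0,1)\to[0,1)$ is $P_i\mu$-regular, and $\alpha=\log\beta/\log\gamma_i$.
\item A sequence is \emph{local of speed $\alpha>0$} if for every $\delta>0$ there is $R$ such that, for all $k$, we have $|\phi_k(x)-\phi_k(x')|\leq\delta$ whenever $\omega_n(x)=\omega_n(x')$ for all $n$ with $|n-\alpha k|\leq R$.
\end{itemize}

\begin{Claim} \label{decouple}
Let $\phi_k(x)=F(T_\beta^kf(x_i))$ be an orbit sequence of irrational speed $\theta$. Suppose that $\int F\,d\lambda_\beta=0$ and that $P_i\mu$ has positive entropy. Let $(w_k)$ be a finite product of orbit sequences of speeds less than $\theta$ and local sequences of speeds different from $\theta$. Then
\begin{equation*}
\frac1N\sum_{k<N}w_k(x)\phi_k(x)\to0\qquad\text{for }\mu\text{ almost every }x.
\end{equation*}
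\end{Claim}
\begin{proof}
Assume $i=1$. Write $\gamma=\gamma_1$, and let $h$ be the entropy of $P_1\mu$. Choose $\eta>0$ so that the speed $\alpha$ of each factor of $w_k$ satisfies
\begin{equation} \label{speeds}
(1+\eta)\alpha<\theta\qquad\text{or}\qquad\alpha>(1+\eta)\theta.
\end{equation}
For $K\in\mathbb{N}$, let $N=N(K)=\lfloor\eta K\rfloor$. For $\epsilon>0$, let
\begin{equation*}
B_K=\Big\{x:\Big|\frac1N\sum_{K\leq k<K+N}w_k(x)\phi_k(x)\Big|\geq2\epsilon\Big\}.
\end{equation*}
It suffices to show that for every $\epsilon$, almost every $x$ lies in only finitely many $B_K$. Indeed, the partial sums $s_K=\sum_{k<K}w_k\phi_k$ then satisfy $s_{K+N(K)}-s_K=o(K)$. Every integer is within $O(1)$ of some $K+N(K)$. So $L=\limsup|s_K|/K$ satisfies $L\leq L/(1+\eta)$, and $L=0$.

By the ergodic and Shannon--McMillan--Breiman Theorems, and the Theorems of Lusin and Egorov, there is a compact set $\mathcal{G}$, of measure as close to $1$ as we like, with the following properties:
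\begin{itemize}
\item The digit sequences of the points of $\mathcal{G}$ satisfy the assumptions of Lemma \ref{count}.
\item The set of points sharing the word $\omega_1^M(x)$ has measure at most $e^{-\bar hM+o(M)}$, uniformly in $x\in\mathcal{G}$.
\item Let $g$ be $f$ or the map in any of the orbit factors, acting on coordinate $j$. Then $g'$ is continuous and non-zero on $P_j\mathcal{G}$, and $g(r')-g(r)=(g'(r)+o(1))(r'-r)$ uniformly for $r,r'\in P_j\mathcal{G}$ as $|r-r'|\to0$. In particular, $g$ is Lipschitz on $P_j\mathcal{G}$.
\end{itemize}
By the Borel--Cantelli Lemma, it is enough to prove that $\mu(\mathcal{G}\cap B_K)<K^{-2}$ for large $K$. Suppose this fails for infinitely many $K$, and consider only those.

Let $M=CK$, where $C$ is a fixed integer larger than $(1+\eta)$ times each of the speeds, including $\theta$. Let $J=(n_K,n_K+n_N]$. We can choose $X\subseteq\mathcal{G}\cap B_K$ whose points have distinct words $\omega_1^M$, with $|X|\geq e^{\bar hM-o(K)}$. Fix a large $R$, and divide $X$ into classes according to the following data:
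\begin{enumerate}
\item The symbols $\omega_n(x)$ for $n\in[1,M]\setminus J$.
\item The first $K$ $\beta$-digits of $f(x_1)$.
\item For each orbit factor of $w_k$, with base $\beta'$ and map $g$ acting on coordinate $j$, the first $K+N+R$ $\beta'$-digits of $g(x_j)$.
\end{enumerate}
By Lemma \ref{count}, there are at most $e^{\bar h(M-|J|)+o(K)}$ possibilities for item (1). Once it is fixed, $f(x_1)$ lies in an interval of length $O(\beta^{-K})$. Also, $g(x_j)$ lies in an interval of length $O(\gamma_j^{-n_K})$, which is $O((\beta')^{-(K+N+R)})$ by \eqref{speeds}. By Lemma \ref{cyl}, there are then only $e^{o(K)}$ possibilities for items (2) and (3).

Some class $X'$ therefore has at least $e^{\bar h|J|-o(K)}$ points. Their words $\omega_J$ are distinct. By the first bound in Lemma \ref{count}, the first coordinates of these points show at least $e^{h|J|-o(K)}$ distinct $\gamma$-digit words in the positions $J$.

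If $R$ is large in terms of $\epsilon$, and $K$ is large, then each $w_k$ with $K\leq k<K+N$ varies by at most $\epsilon$ on $X'$. For the orbit factors this follows from item (3) and uniform continuity. For a local factor of speed $\alpha$ it follows from item (1), since by \eqref{speeds} the positions within $R$ of $\alpha k$ lie in $[1,M]\setminus J$.

Fix $x^*\in X'$, and define
\begin{equation*}
E_N=\big\{(T_\gamma^{n_K}x_1,\;T_\beta^Kf(x_1)):x\in X'\big\},\qquad w_{N,k}=w_{K+k}(x^*).
\end{equation*}
Assumption (3) of Theorem \ref{slice} holds by the previous paragraph. Assumption (1) holds for the measure $P_1\mu$, since frequencies converge uniformly on $\mathcal{G}$ and $|J|$ is comparable to $K$. By items (1) and (2), the slope between any two points of $E_N$ has the form
\begin{equation} \label{slope}
\frac{\beta^K(f(x_1)-f(x_1'))}{\gamma^{n_K}(x_1-x_1')}=\gamma^{u_K}f'(x_1^*)+o(1),
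\end{equation}
uniformly. Along a subsequence, $\gamma^{u_K}f'(x_1^*)$ converges to some $t\neq0$, and so assumption (2) holds. But $P_1E_N$ meets at least $e^{hn_N-o(N)}$ cylinders of generation $n_N$. This contradicts Theorem \ref{slice}.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{multi}} It suffices to find the almost sure limit of the averages of
\begin{equation*}
\Psi(S^kx)\prod_{i=1}^sF_i(T_{\beta_i}^kf_i(x_i))
\end{equation*}
for $\Psi$ and $F_i$ in countable dense sets of continuous functions. Write each $F_i$ as the sum of $\int F_i\,d\lambda_{\beta_i}$ and a function of integral zero, and expand the product. By the ergodic Theorem, the term containing only the constants contributes $\int\Psi\,d\mu\cdot\prod_i\int F_i\,d\lambda_{\beta_i}$.

In any other term, take the zero mean factor of largest speed as $\phi_k$. The remaining zero mean factors are slower. The sequence $\Psi(S^kx)$ is local of speed $1$, and this differs from the irrational speed of $\phi_k$. After scaling the functions, Claim \ref{decouple} shows that the term contributes $0$. \qed

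\medskip
Theorem \ref{main} follows by taking all $\gamma_i=\gamma$, $s=d$, and the image of $\mu$ under $x\mapsto(x,\dots,x)$.

Claim \ref{decouple} also covers the remaining case of two integer bases, where $m\not\sim p$ and $n^b=p^a$ for positive integers $a,b$. Here $\Psi(T_n^kx)$ is local of speed $a/b$ for continuous $\Psi$ on the circle. So $(T_m^kx,T_n^kx)$ almost surely equidistributes for $\lambda\times\rho_x$, where $\rho_x$ is the limiting distribution of $(T_n^kx)$. The latter exists almost surely by the ergodic Theorem for $T_p^a$.

\section{Dependent bases} \label{sec dep}
When $\theta$ is rational, the slopes do not equidistribute. In place of Claim \ref{projection} we use the following result.

\begin{theorem} (Jordan and Rapaport, \cite[Theorem 1.1]{JR}) \label{JR}
Let $\varphi_i(r)=(r+d_i)/q$, $i\in\Lambda$, be finitely many maps of $\mathbb{R}$, with $q>1$. Suppose there is $\rho>0$ such that, for infinitely many $\ell$, the points $\varphi_{i_1}\circ\dots\circ\varphi_{i_\ell}(0)$ given by distinct words are at least $\rho^\ell$ apart. If $(i_k)$ is an ergodic $\Lambda$ valued process of entropy $\chi$, then the law of $\sum_{k\geq1}d_{i_k}q^{-k}$ is exact dimensional, of dimension $\min(1,\chi/\log q)$.
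\end{theorem}

\begin{Claim} \label{slice dep}
The conclusion of Theorem \ref{slice} also holds when $\gamma=p$ and $\beta=m$ are integers with $m\sim p$, provided that $t$ is irrational and $F(y)=e(y)$.
\end{Claim}
\begin{proof}
Suppose first that $\beta=q$ is an integer power of $p$, and that all the weights are equal to $1$. Then $u_k=0$, and $a_k$ may be viewed as the $k$-th digit of $x$ in base $q$. We repeat Section \ref{sec slice}. Along a subsequence the weights remain a single constant, and $\bar u=0$ identically, so the convergence of its law is trivial. The only other use of the irrationality of $\theta$, there or in Claim \ref{rigidity}, was through Claim \ref{projection}. So it is enough to prove that Claim for ergodic $\nu$ with $u=0$ and $w$ constant.

Consider the maps $\varphi_{a,b}(r)=(r+b-ta)/q$ for $0\leq a,b<q$. They satisfy the separation condition of Theorem \ref{JR}, by an observation of Shmerkin and Solomyak recorded in \cite{HoInv}. To check it, note that two distinct words of length $\ell$ give points at distance $q^{-\ell}|B-tA|$, where $(A,B)\in\mathbb{Z}^2\setminus\{0\}$ and $|A|<q^\ell$. If $L$ is a continued fraction denominator of $t$, then $|B-tA|\geq1/(2L)$ whenever $(A,B)\neq0$ and $|A|<L$. Now choose $\ell$ with $q^\ell\leq L<q^{\ell+1}$. Since $t$ is irrational, this gives infinitely many $\ell$.

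The variable $c$ differs by $O(1)$ from $q^\ell\sum_k(b_k-ta_k)q^{-k}$. The entropy dimension of an exact dimensional measure equals its dimension. So Theorem \ref{JR} gives $H_\nu(c)=\ell\min(\log q,h_\nu(v))+o(\ell)$, and
\begin{equation*}
\Delta_\ell(\nu)=H_\nu(V)-H_\nu(c)=\ell\,(h_\nu(v)-\log q)^++o(\ell).
\end{equation*}
This proves the special case.

Now suppose that the Claim fails in general. We may pass to subsequences, and to subsets of $E_N$ that meet a fixed proportion of the $\mathcal{N}_N$ cylinders. Each weight is the average of two numbers of modulus $1$, so we may assume $|w_{N,k}|=1$. Choose $r$ such that $q=m^r$ is an integer power of $p$ and $q>100/\epsilon$. Put $N'=\lfloor N/r\rfloor$. We may assume that, for some fixed $0\leq j<r$,
\begin{equation*}
\Big|\frac1{N'}\sum_{k<N'}w_{N,rk+j}\,e(q^km^jy)\Big|\geq\epsilon/2\qquad\text{on }E_N.
\end{equation*}
By choosing its digits in base $q$, find $y_N\in[0,1)$ with $|e(q^ky_N)-w_{N,rk+j}|\leq2\pi/q$ for all $k<N'$. We may assume that $\lfloor m^jy+y_N\rfloor$ is constant on $E_N$. The sets
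\begin{equation*}
\{(x,\;m^jy+y_N\bmod1):(x,y)\in E_N\}
\end{equation*}
then satisfy the assumptions of the special case, with parameters $N'$, $m^jt$ and $\epsilon/4$. The relevant generation of $p$-cylinders has changed by $O(1)$, so we have a contradiction.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{dependent}} First, Claim \ref{decouple} remains true for $S=T_p$ and $\phi_k(x)=e(m^kf(x))$ with $m\sim p$, provided $f'$ is irrational almost everywhere. Indeed, choose $\mathcal{G}$ so that $f'$ is irrational on it. In \eqref{slope}, the numbers $f'(x^*)$ lie in the compact set $f'(\mathcal{G})$ of irrationals, and $p^{u_K}=m^K/p^{n_K}$ takes finitely many values, all rational. So the limit $t$ is irrational, and we use Claim \ref{slice dep} in place of Theorem \ref{slice}.

By Weyl's criterion and the ergodic Theorem, it remains to show that the averages of
\begin{equation*}
e(l_0p^kx)\prod_{i=1}^de(l_im_i^kf_i(x))
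\end{equation*}
tend to zero almost surely, for all integers $l_0,\dots,l_d$ with $(l_1,\dots,l_d)\neq0$. For each base $m$ that occurs with a non-zero $l_i$, put $g_m=\sum_{i:\,m_i=m}l_if_i$. By assumption, $g_m$ is $\mu$-regular, and $g_m'$ is almost everywhere irrational if $m\sim p$. Let $m$ be the largest of these bases, and take $\phi_k=e(m^kg_m(x))$. The other bases give slower orbit sequences. If $m\neq p$, then $e(l_0p^kx)$ is local of speed $1\neq\theta$. If $m=p$, absorb this factor by adding $l_0x$ to $g_m$, which keeps the derivative irrational. In either case Claim \ref{decouple}, or its extension above, applies. \qed

\medskip
To see that the condition is sharp, let $f_i(x)=t_ix$, and suppose it fails for the base $m$. Then $\sum_{m_i=m}l_it_i=l$ for some integers $l_i$, not all zero, and some integer $l$, with $l=0$ unless $m\sim p$. The corresponding non-trivial character takes the value $e(lm^kx)$ along the orbit. If $l=0$, it is identically $1$. Otherwise $m^b=p^a$ for some $a,b\geq1$, and $\int e(lm^kx)\,d\mu$ has period $b$ in $k$. These $b$ integrals all have positive real part if $\mu$ is a non-degenerate Bernoulli measure giving the digit $0$ probability close enough to $1$. So the averages cannot tend to zero almost surely.

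\section{Perturbing the initial point in zero entropy}
\begin{Proposition} \label{zero}
Let $p,m\geq2$ be integers, and let $\mu$ be a $T_p$ invariant measure of zero entropy. For a residual set of $f\in C^1([0,1])$, the set of $x$ for which $f(x)$ is not normal in base $m$ has positive $\mu$ measure. In particular, some $f$ with $f'>0$ everywhere has this property.
\end{Proposition}
\begin{proof}
Fix an integer $r$, large in terms of $p$ and $m$. Let $\psi:\mathbb{R}/\mathbb{Z}\to[0,1]$ be continuous, equal to $1$ within distance $3m^{-r}$ of $0$, with $\int\psi\,d\lambda<1/(4r)$. Let $\mathcal{U}_L$ be the set of $f\in C^1([0,1])$ such that
\begin{equation} \label{open}
\frac1N\sum_{k<N}\int\psi(m^kf(x))\,d\mu(x)>\frac1{4r}\qquad\text{for some }N\geq L.
\end{equation}
This condition is open in the uniform norm. By Fatou's Lemma, every $f\in\bigcap_L\mathcal{U}_L$ has the required property. So we must show that $\mathcal{U}_L$ is dense. Given $f\in C^1([0,1])$, it suffices to find $g$, with arbitrarily small uniform norm and Lipschitz constant, such that $f+g$ satisfies \eqref{open}. We can then smooth $g$ by convolution.

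Fix a large $R$. Call a $p$-adic interval $A$ \emph{heavy} if $\mu(A)>2^{-j/(2R)}\mu(A^{(j)})$ for each of its ancestors $A^{(j)}\subseteq[0,1)$, where $A^{(j)}$ lies $j\geq1$ generations above $A$. Any interval has fewer than $2^{j/(2R)}$ heavy descendants $j$ generations below it.

Let $\iota_n(x)$ be $-\log_2$ of the mass of the generation $n$ interval containing $x$. This is non-decreasing in $n$. If that interval is not heavy, then $\iota_n(x)-\iota_{n-j}(x)\geq j/(2R)$ for some $1\leq j\leq n$. Cover the non-heavy generations $n\leq M$ by disjoint ranges $(n-j,n]$ of this kind, working down from the largest. It follows that there are at most $2R\,\iota_M(x)$ of them. Zero entropy means that $\int\iota_M\,d\mu=o(M)$. So the total mass of the heavy intervals of generation $n$ tends to $1$ in density.

Put $n_k=\lfloor k\log m/\log p\rfloor$, and consider the multiples $k$ of $r$ in $[k_0,N)$, where $k_0$ is large. For a heavy interval $A$ of generation $n_k+R$, let $A^*$ be its ancestor of generation $n_k-R$. Distinct $A$ have distinct $A^*$. Choose a family $\mathcal{H}_k$ of these intervals $A$, carrying at least a third of their total mass, such that the concentric triples $3A^*$ have disjoint interiors.

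Let $A\in\mathcal{H}_k$, and let $D$ be one of the two outer thirds of $3A^*$. Let $k'>k$, and put $s=n_{k'}-n_k$. If $B\in\mathcal{H}_{k'}$ and $3B^*$ overlaps $D$, then $B\subseteq3D$. There are at most $3\cdot2^{(s+2R)/(2R)}\leq6\cdot2^{s/2}$ such $B$, and each $3B^*$ has length $3p^{-s}|D|$. Summing over $k'$, the later triples cover at most
\begin{equation*}
18|D|\sum_{s\geq n_r}2^{-s/2}\leq|D|/2
\end{equation*}
of $D$, by the choice of $r$.

Hence there is a function $\psi_A:\mathbb{R}\to[0,1]$ that equals $1$ on $A^*$, vanishes outside $3A^*$, has Lipschitz constant at most $2/|A^*|$, and has derivative zero almost everywhere on all the later triples. The derivatives of the different $\psi_A$ are then non-zero on essentially disjoint sets. Define
\begin{equation*}
g=\sum_k\sum_{A\in\mathcal{H}_k}c_A\psi_A,\qquad0\leq c_A<m^{-k}.
\end{equation*}
The $c_A$ are chosen in increasing order of $k$. If $g_k$ denotes the sum up to stage $k$, we require that $m^k(f+g_k)$ be an integer at the left endpoint of each $A\in\mathcal{H}_k$.

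We have $|g|\leq2m^{-k_0}$, and $g$ and all the $g_k$ are $2p^{-R}$-Lipschitz. For $x\in A\in\mathcal{H}_k$, the distance from $m^k(f+g)(x)$ to $\mathbb{Z}$ is at most
\begin{equation*}
(\max|f'|+2p^{-R})\,p^{1-R}+\sum_{j\geq1}m^{-rj}\leq3m^{-r},
\end{equation*}
provided $R$ is large. So the average in \eqref{open} for $f+g$ is at least $\frac1N\sum_k\mu(\bigcup\mathcal{H}_k)$. This is at least $\frac1{3r}-o(1)$ as $N\to\infty$, and the proof is complete.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Algom} A. Algom, A simultaneous version of Host's equidistribution Theorem, \emph{Trans. Amer. Math. Soc.} 373 (2020), 8439--8462.
\bibitem{Algom2} A. Algom, Actions of diagonal endomorphisms on conformally invariant measures on the 2-torus, arXiv:2001.07246.
\bibitem{AlgomSurvey} A. Algom, Recent progress on pointwise normality of self-similar measures, arXiv:2504.18192.
\bibitem{Algom3} A. Algom, Ergodic $\times p$-invariant measures on $\mathbb{T}^2$ with no dimension dropping projections, arXiv:2608.29569.
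\bibitem{Austin} T. Austin, A new dynamical proof of the Shmerkin--Wu theorem, arXiv:2009.01292.
\bibitem{DGW} Y. Dayan, A. Ganguly and B. Weiss, Random walks on tori and normal numbers in self-similar sets, \emph{Amer. J. Math.} 146 (2024).
\bibitem{Fishbein} N. Fishbein, Some measure rigidity and equidistribution results for $\beta$-maps, arXiv:2303.10609.
\bibitem{Fur} H. Furstenberg, Intersections of Cantor sets and transversality of semigroups, in \emph{Problems in Analysis}, Princeton Univ. Press, 1970, 41--59.
\bibitem{HoInv} M. Hochman, On self-similar sets with overlaps and inverse theorems for entropy, \emph{Ann. of Math.} 180 (2014), 773--822.
\bibitem{HoShort} M. Hochman, A short proof of Host's equidistribution theorem, arXiv:2103.08938.
\bibitem{HoZero} M. Hochman, Dense times-$b$ orbits from times-$a$ invariant sets and measures, in zero entropy, arXiv:2609.21481.
\bibitem{HS} M. Hochman and P. Shmerkin, Equidistribution from fractal measures, \emph{Invent. Math.} 202 (2015), 427--479.
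\bibitem{Hofbauer} F. Hofbauer, $\beta$-shifts have unique maximal measure, \emph{Monatsh. Math.} 85 (1978), 189--198.
\bibitem{Host} B. Host, Nombres normaux, entropie, translations, \emph{Israel J. Math.} 91 (1995), 419--428.
\bibitem{Johnson} A. Johnson, Measures on the circle invariant under multiplication by a nonlacunary subsemigroup of the integers, \emph{Israel J. Math.} 77 (1992), 211--240.
\bibitem{JR} T. Jordan and A. Rapaport, Dimension of ergodic measures projected onto self-similar sets with overlaps, \emph{Proc. Lond. Math. Soc.} 122 (2021), 191--206.
\bibitem{Lin} E. Lindenstrauss, $p$-adic foliation and equidistribution, \emph{Israel J. Math.} 122 (2001), 29--42.
\bibitem{MP} D. Meiri and Y. Peres, Bi-invariant sets and measures have integer Hausdorff dimension, \emph{Ergodic Theory Dynam. Systems} 19 (1999), 523--534.
\bibitem{Parry} W. Parry, On the $\beta$-expansions of real numbers, \emph{Acta Math. Acad. Sci. Hungar.} 11 (1960), 401--416.
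\bibitem{Renyi} A. R\'enyi, Representations for real numbers and their ergodic properties, \emph{Acta Math. Acad. Sci. Hungar.} 8 (1957), 477--493.
\bibitem{Rokhlin} V. A. Rokhlin, Exact endomorphisms of a Lebesgue space, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 25 (1961), 499--530.
\bibitem{Rudolph} D. Rudolph, $\times2$ and $\times3$ invariant measures and entropy, \emph{Ergodic Theory Dynam. Systems} 10 (1990), 395--406.
\bibitem{Shmerkin} P. Shmerkin, On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions, \emph{Ann. of Math.} 189 (2019), 319--391.
\bibitem{Wu} M. Wu, A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets, \emph{Ann. of Math.} 189 (2019), 707--751.
\end{thebibliography}

\end{document}
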